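\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Kb}{\overline K}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Lie}{Lie}
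\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Jumps of N\'eron models of wound groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14L15 (primary), 14G20, 14L05, 14E18 (secondary)}

\begin{abstract}
Let $K$ be a complete discretely valued field whose residue field $k$ is
separably closed of characteristic $p>0$, with $[k:k^p]$ finite. Let $G$ be
a smooth connected commutative algebraic group over $K$ containing no copy
of $\Ga$. We show that the jumps of Edixhoven's filtration on the N\'eron
model of $G$ are rational numbers, and that the $p$-part of the component
group stabilizes in the tower of tame extensions of $K$. When $k$ is
algebraically closed, we deduce that the motivic zeta function of $G$ is
rational. The group $G$ need not be semi-abelian or unirational; in
particular, all commutative wound unipotent groups are covered.
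\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a complete discretely valued field with uniformizer $\pi$, whose
residue field $k$ is separably closed of characteristic $p>0$. A smooth
connected commutative algebraic group $G$ over $K$ is called \emph{wound}
if it has no subgroup isomorphic to $\Ga$. This is the condition for $G$ to
have a N\'eron model $\cG$, locally of finite type (\cite{BLR}, 10.2/2).
For $d$ prime to $p$, let $\cO(d)$ be the ring of integers of
$K(d)=K(\pi^{1/d})$, and let $\cG(d)$ be the N\'eron model of $G$ over
$\cO(d)$. The difference between $\cG(d)$ and the base change of $\cG$ is
measured by the integers $0\le j_1(d)\le\dots\le j_g(d)$, where $g=\dim G$,
defined by
\[
\Lie\cG(d)\big/\big(\Lie\cG\otimes\cO(d)\big)\simeq
\bigoplus_{1\le i\le g}\cO(d)/(\pi^{j_i(d)/d}).
\]
As $d$ becomes more and more divisible, $j_i(d)/d$ tends to a real number
$j_i$. These limits are the \emph{jumps} of $G$. They were introduced for
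abelian varieties by Edixhoven \cite{Ed}, as the breaks of a filtration on
the special fiber of $\cG$, and he asked whether they are rational (see also
\cite{HN3}, Question 10.1.2).

Halle and Nicaise proved rationality for tamely ramified semi-abelian
varieties \cite{HN2} and, when $k$ is algebraically closed, for Jacobians of
smooth curves of index one (\cite{HN3}, see also \cite{EHN}). Overkamp
\cite{Ov} treated Jacobians of certain singular curves. Recently Overkamp
and Vanni \cite{OV} considered the question for all wound groups. For
algebraically closed $k$ they settled it for unirational groups and for
abelian varieties with potentially totally multiplicative reduction. For
imperfect $k$ they settled it for a class of tori.

Here we make \emph{no assumption} on the structure of the wound group $G$,
and we allow imperfect residue fields. In characteristic $p$, this brings in
the wound unipotent groups which are not unirational, the pseudo-abelian
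varieties, and the Jacobians of regular curves which are not smooth. No
semi-stable reduction theorem is available for such groups, and they behave
differently from semi-abelian varieties. Example \ref{ex1} gives groups of
dimension one, all split by the same extension of degree $p$, whose jumps
have unbounded denominators. Example \ref{ex2} shows that making the residue
field perfect can change the jumps. Our main result answers the question for
all wound groups.
\medskip

{\sc Theorem \ref{main}} \ {\it Suppose that $[k:k^p]$ is finite, and let
$G$ be a wound group over $K$. Then the jumps $j_1,\dots,j_g$ of $G$ are
rational numbers in $[0,1)$, and $j_i(d)=\lfloor dj_i\rfloor$ for every $d$
prime to $p$.}
\medskip

The hypothesis on $k$ holds when $k$ is algebraically closed, and more
generally when $k$ is the separable closure of a finitely generated
extension of a perfect field.

The method also controls the component group $\Phi(d)$ of $\cG(d)$. We prove
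that its $p$-primary torsion is bounded independently of $d$, and that
$|\Phi(d)_\tors|$ is a monomial in $d$ on each class modulo a fixed integer
(Theorem \ref{components}). Let $\cG(d)_k^{\mathrm{qc}}$ be the preimage of
$\Phi(d)_\tors$ in the special fiber of $\cG(d)$. The \emph{motivic zeta
function} of $G$ (\cite{HN2}, \cite{OV}) is
\[
Z_G(x)=\sum_{p\nmid d}\,[\cG(d)_k^{\mathrm{qc}}]\,
\LL^{j_1(d)+\dots+j_g(d)}x^d\in K_0(\mathrm{Var}_k)[[x]],
\]
where $\LL$ is the class of the affine line. When $k$ is algebraically
closed, we show that $Z_G(x)$ is a rational function for every wound group
(Theorem \ref{zeta}).
\medskip

The paper is arranged as follows. The two examples are in
\S\ref{examples}. Section \ref{curves} contains preliminaries on the radius
of a curve on a formal group. The proof of Theorem \ref{main} occupies
\S\ref{model} to \S\ref{jumps}, and has three steps.

(1) Over a suitable finite extension $L/K$, there is a single smooth model
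$\cH$ of $G_L$ which receives the identity components of all the $\cG(d)$
(Proposition \ref{ambient}). The jumps are then the largest radii of
$K$-rational curves on the formal group of $\cH$ with prescribed tangent
vectors (Proposition \ref{comparison}).

(2) We lift curves from $Q=(\Res_{L/K}G_L)/G$ to $\Res_{L/K}G_L$. Consider
the curves on $Q$ whose radius exceeds the radii of all their liftings by a
fixed amount. For these, the supremum of the radii of the liftings takes
only finitely many values modulo $\Z$ (Theorem \ref{finite}). This is the
heart of the proof.

(3) If a jump $j$ is not in $\Z[1/p]$, the tails of an extremal curve show
that $p^nj$ is one of these values for infinitely many $n$
(Proposition \ref{rational}). Hence $j$ is rational.

In \S\ref{last} we apply the same finiteness theorem to component groups
and to the zeta function.
\medskip

Several ideas come from elsewhere. The $p$-typical curves of \S\ref{curves}
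are those of Cartier \cite{Ca}. Measuring a tangent vector by the largest
disc tangent to it is the principle of the Kobayashi--Royden metric.
Deducing rationality from discreteness and multiplication by $p$ is the
argument used for $F$-jumping numbers in \cite{BMS}. The computation of the
prime-to-$p$ part of the component groups in \S\ref{last} is essentially
the one made by Halle and Nicaise \cite{HN1} in the tame case.
\medskip

\noindent{\bf Convention} The field $K$ is as above, and \emph{$[k:k^p]$ is
always finite}. We fix an algebraic closure $\Kb$, with valuation $v$
normalized by $v(\pi)=1$, and a compatible system of powers $\pi^r$,
$r\in\Z_{(p)}$. The valuation of a vector is the minimum of the valuations
of its coordinates. For a subfield $M$ of $\Kb$ containing $K$, we write
$\cO_M$ and $\m_M$ for its valuation ring and maximal ideal. We denote by
$\N'$ the set of positive integers prime to $p$, and by
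$K^t=\bigcup_{d\in\N'}K(d)$ the maximal tame extension of $K$.

All groups are commutative. The letter $G$ denotes a wound group over $K$,
of dimension $g$, with Lie algebra $\g$. It remains wound over $K^t$. We put
$N(d)=\cG(d)^0(\cO(d))$, so that $\Phi(d)=G(K(d))/N(d)$. This group is
finitely generated, as one sees by dividing by the maximal split torus and
using \cite{BLR}, 10.2/1.

\section{Two examples}\label{examples}

The first example shows that the dimension and a splitting field of $G$ do
not bound the denominators of the jumps, nor the degree in which the
component groups stabilize. The second shows that the case of an imperfect
residue field does not reduce to the perfect case by base change.

\begin{example}\label{ex1}
Let $K=k((t))$ with $k$ algebraically closed, let $q>1$ be a power of $p$,
and let $G$ be the subgroup of $\Ga^2$ given by
\[
y^p=x+tx^q.
\]
It becomes isomorphic to $\Ga$ over $K(t^{1/p})$. Its regular completion has
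genus $(p-1)(q-2)/2$, so it is not unirational if $q>2$. Put
$j=1/(p(q-1))$.

Let $(x,y)$ be a point over a valued extension of $K$ with value group
contained in $\Z_{(p)}$. If $v(x)<-1/(q-1)$, then $pv(y)=1+qv(x)$, which is
impossible. So $v(x)\ge-1/(q-1)$ and $v(y)>-j$. In particular $G$ is wound.
Applying this to the Gauss valuation of $\cO(d)[[T]]$, we see that
$t^{-r}\partial_y\in\Lie\cG(d)$ implies $r<j$. On the other hand, $G$
contains the formal curve
\[
y=T,\qquad x=\sum_{i\ge0}(-1)^it^{(q^i-1)/(q-1)}T^{pq^i}.
\]
If $r\in d^{-1}\Z$ and $r<j$, replacing $T$ with $t^{-r}T$ gives a point
over $\cO(d)[[T]][1/t]$, so $t^{-r}\partial_y\in\Lie\cG(d)$ by
Lemma \ref{popescu}. Hence the jump of $G$ is $j$.

Suppose $q>2$. Then all points of $G(K)$ are integral, so the equation
defines the N\'eron model over $\cO_K$, and $\Phi(1)=0$. If $q-1$ divides
$d$, the reduction of $X=t^{1/(q-1)}x$ maps $\Phi(d)$ onto the group of the
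$q$ roots of $X+X^q$.
\end{example}

\begin{example}\label{ex2}
Let $k$ be a separable closure of $\mathbb F_p(b)$, let $K=k((t))$, and let
$G$ be given by $y^p=x+bx^p$. As $b\notin k^p$, all points of $G(K(d))$ are
integral. So this equation defines $\cG(d)$ for every $d$, and the jump is
$0$.

Under the obvious embedding of $K$ in $\overline k((t))$, the group $G$
becomes $\Ga$, which has no N\'eron model. By Hensel's lemma there is another
embedding, with $t\mapsto t$ and $b\mapsto b+t$. Under it the equation
becomes $(y-b^{1/p}x)^p=x+tx^p$, and the jump becomes $1/(p(p-1))$. Both
embeddings have ramification index one.
\end{example}

\section{Curves on formal groups}\label{curves}

In this section $L/K$ is a finite extension whose degree is a power of $p$,
and $e$ is its ramification index. For $d\in\N'$, the algebra
$L(d)=L\otimes_KK(d)$ is a field, with value group $(ed)^{-1}\Z$ and with
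the same residue field as $L$. Let $F$ be a commutative formal group law of
dimension $h$ over $\cO_L$. Our aim is to describe the curves on $F$, and to
present the group $F(\m_{L(d)})$ in terms of curves
(Proposition \ref{points}).

\begin{definition}
A \emph{curve} on $F$ is a series $\gamma=\sum_{m\ge1}c_mT^m$ with
$c_m\in L^h$. Its \emph{tangent vector} is $c_1$ and its \emph{radius} is
\[
w(\gamma)=\inf_{m\ge1}v(c_m)/m\in\R\cup\{\pm\infty\}.
\]
The curves form a $\Z_{(p)}$-module $C(F)$ under the law $F$, and sums of
curves are always taken for this law. We put
$C(F)^r=\{\gamma\mid w(\gamma)\ge r\}$.
\end{definition}

The scalar series without constant term such that $v(c_m)\ge mr$ for all
$m$ are stable under products and under $\cO_L$-linear combinations. Hence
substitution into power series over $\cO_L$ without constant term does not
decrease the radius. In particular $C(F)^r$ is a $\Z_{(p)}$-submodule of
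$C(F)$. It is closed for coefficientwise convergence. For $a\in L$, define
endomorphisms $[a]$ and $V$ of $C(F)$ by $[a]\gamma=\gamma(aT)$ and
$V\gamma=\gamma(T^p)$. For $a\ne0$ we have
\[
w([a]\gamma)=w(\gamma)+v(a),\qquad w(V\gamma)=w(\gamma)/p.
\]

Let $\Lambda$ be the monoid ring over $\Z$ of the multiplicative monoid
$\cO_K$. It acts on $C(F)^r$ through the operators $[a]$. The next lemma is
the only place where the finiteness of $[k:k^p]$ is used.

\begin{lemma}\label{length}
Let $W$ be an $\cO_K$-module of finite length and let $m\ge1$. If each
$[a]$ acts on $W$ as multiplication by $a^m$, then $W$ has finite length
over $\Lambda$.
\end{lemma}

\begin{proof}
We may suppose $W=k$. As $k$ is separably closed, its $m$-th powers form the
subfield $k^{p^i}$, where $p^i$ is the $p$-part of $m$. The degree of $k$
over this subfield is finite.
\end{proof}

\begin{lemma}\label{compact}
Let $r\in\R$. A decreasing sequence of closed cosets of
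$\Lambda$-submodules of $C(F)^r$ has non-empty intersection.
\end{lemma}

\begin{proof}
Let $J_n$ be the submodule of $C(F)^r$ defined by $v(c_m)\ge mr+n$ for
$m\le n$. Then $C(F)^r=\varprojlim C(F)^r/J_n$ as a topological group.
Filtering by the order in $T$ and using Lemma \ref{length}, we see that
$C(F)^r/J_n$ has finite length. So the images of the cosets in this quotient
are eventually constant. These stable images form an inverse system with
surjective transition maps, and any element of its limit lies in all the
cosets.
\end{proof}

For a prime $\ell\ne p$, the $\ell$-th roots of unity lie in $\cO_K$. Put
$\varepsilon_\ell=\ell^{-1}\sum_{\zeta^\ell=1}[\zeta]$. These operators are
commuting idempotents, and they commute with $V$ and with the $[a]$. A curve
is \emph{$p$-typical} if it is killed by all of them. Since
$\varepsilon_\ell\gamma$ is a series in $T^\ell$, the product
$\prod_\ell(1-\varepsilon_\ell)\gamma$ converges $T$-adically. It is a
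$p$-typical curve with the same tangent vector as $\gamma$ and with radius
at least $w(\gamma)$. We call it the \emph{$p$-typical part} of $\gamma$.

Let $\eta_1,\dots,\eta_h$ be the $p$-typical parts of the coordinate axes.
For $c=(a_1,\dots,a_h)\in L^h$, put $E(c)=\sum_i[a_i]\eta_i$. This is a
$p$-typical curve with tangent vector $c$ and radius $v(c)$.

\begin{lemma}\label{expansion}
Every $p$-typical curve $\gamma$ can be written as
$\gamma=\sum_{i\ge0}V^iE(u_i)$, with $u_i\in L^h$ and
$v(u_i)\ge p^iw(\gamma)$.
\end{lemma}

\begin{proof}
If the lowest term of a non-zero curve has degree divisible by a prime
$\ell\ne p$, then $\varepsilon_\ell$ preserves that term. So the lowest term
of $\gamma$ has the form $u_iT^{p^i}$, and $v(u_i)\ge p^iw(\gamma)$. The
curve $\gamma-V^iE(u_i)$ is $p$-typical, has radius at least $w(\gamma)$,
and vanishes to higher order. Now iterate.
\end{proof}

For $r\in\R$, let $\delta(r)$ be the smallest positive number such that
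$r+\delta(r)\in e^{-1}\Z$. Put $\delta_0=1/(pe)$.

\begin{lemma}\label{gap}
For every $r\in\R$, there are infinitely many $n\ge1$ such that
$\delta(p^nr)\ge\delta_0$.
\end{lemma}

\begin{proof}
If $\delta(r)<\delta_0$, then $\delta(pr)=p\,\delta(r)$. As $\delta$ is
positive and bounded, this cannot go on indefinitely.
\end{proof}

Now let $r\in\Z_{(p)}$. Let $n$ be the least positive integer such that
$(p^n-1)r\in\Z$, and let $q=p^n$. Define an endomorphism $\theta_r$ of
$C(F)$ by
\[
(\theta_r\gamma)(T)=\gamma(\pi^{(q-1)r}T^q).
\]
It preserves $p$-typical curves, and
$w(\theta_r\gamma)-r=(w(\gamma)-r)/q$. If $w(\gamma)>r$, then $\gamma$ and
$\theta_r\gamma$ converge at $T=\pi^{-r}$ and take the same value there. Let
$P_r(F)$ be the group of $p$-typical curves of radius at least
$r+\delta(r)/q$, and let $P'_r(F)$ be the subgroup of those of radius at
least $r+\delta(r)$.

\begin{proposition}\label{points}
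Let $d\in\N'$, and let $\Omega\subset d^{-1}\Z$ be a set of representatives
for the orbits of multiplication by $p$ on $d^{-1}\Z/\Z$. Then the sequence
\[
\bigoplus_{r\in\Omega}P'_r(F)\xrightarrow{\ (1-\theta_r)_r\ }
\bigoplus_{r\in\Omega}P_r(F)\longrightarrow F(\m_{L(d)})\longrightarrow0,
\]
where the second map is $(\gamma_r)_r\mapsto\sum_r\gamma_r(\pi^{-r})$, is
exact.
\end{proposition}

\begin{proof}
The sequence is a complex. Give a term $c_mT^m$ of a curve in $P_r(F)$ the
\emph{level} $v(c_m)-mr$. For $c_m\ne0$ this is a positive element of
$(ed)^{-1}\Z$. Filter $P_r(F)$ and $P'_r(F)$ by the minimum of the levels,
and filter $F(\m_{L(d)})$ by the valuation. These filtrations are separated
and complete, and the maps respect them. So it is enough to prove exactness
on the graded pieces of each level $x>0$. On these pieces the group law is
ordinary addition. Let $W$ be the graded piece of level $x$ of
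$F(\m_{L(d)})$.

As $e$ is prime to $d$, there is a unique $r\in\Omega$, and a unique $i_0$
with $0\le i_0<n$, such that $x+p^{i_0}r\in e^{-1}\Z$. Here $n$ and $q$ are
those attached to $r$. Let $r'\in\Omega$, and let $\gamma\in P_{r'}(F)$ have
all its terms of level at least $x$. The relations
$\varepsilon_\ell\gamma=0$ show that its terms of level $x$ have the form
$cT^{p^i}$. Such a term can occur only if $r'=r$ and $i$ belongs to
\[
I=\{i\ge0\mid i\equiv i_0 \bmod n,\ \ p^i\delta(r)\le qx\}.
\]
Conversely, if $i\in I$ and $v(c)=x+p^ir$, then $V^iE(c)$ lies in $P_r(F)$,
and all its terms other than $cT^{p^i}$ have level greater than $x$. The
maps $cT^{p^i}\mapsto c\pi^{-p^ir}$ therefore identify the graded piece of
the middle group with $W^I$. In the same way, the graded piece of the left
group is $W^{I'}$, where $I'=\{i\in I\mid i+n\in I\}$.

The number $r+p^{n-i_0}x$ is congruent to $p^{n-i_0}(x+p^{i_0}r)$ modulo
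$\Z$, so it lies in $e^{-1}\Z$. Hence $p^{n-i_0}x\ge\delta(r)$, that is,
$i_0\in I$. Thus $I$ is a non-empty finite arithmetic progression of
difference $n$. The map $W^I\to W$ is the sum of the components, and
$\theta_r:W^{I'}\to W^I$ is the shift $i\mapsto i+n$. So the graded sequence
is exact.
\end{proof}

\section{A common model for the tame extensions}\label{model}

In this section we construct a model of $G$, over a finite extension of
$K$, which receives all the $\cG(d)^0$. We first record two properties of
N\'eron models. The first is \cite{Ed}, Theorem 4.2, whose proof applies to
all wound groups (see \cite{OV}, \S2.1).

\begin{lemma}\label{fixed}
Let $d\in\N'$ and let $d'$ divide $d$. Then $\cG(d')$ is the scheme of fixed
points of $\Gal(K(d)/K(d'))$ in $\Res_{\cO(d)/\cO(d')}\cG(d)$. In particular
\[
\Lie\cG(d')=\Lie\cG(d)\cap(\g\otimes K(d')).
\]
\end{lemma}

\begin{lemma}\label{popescu}
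Let $A=\cO(d)[[T]]$. Then $\cG(d)(A)=G(A[1/\pi])$.
\end{lemma}

\begin{proof}
The ring $\cO(d)$ is excellent, so the map $\cO(d)\to A$ is regular. By
Popescu's theorem \cite{Po}, $A$ is a filtered colimit of smooth
$\cO(d)$-algebras. The N\'eron mapping property applies to each of them.
\end{proof}

Let $X$ be a variety. A subset of $X(\Kb)$ is \emph{bounded} if it is a
finite union of subsets of affine open subschemes, on each of which every
regular function is bounded. Boundedness is preserved by products, by images
under morphisms, and by preimages under closed immersions (\cite{BLR},
\S1.1).

\begin{lemma}\label{bounded}
Let $G'$ be a smooth connected group over $K^t$ which contains neither $\Ga$
nor $\Gm$. Then $G'(K^t)$ is bounded.
\end{lemma}

\begin{proof}
By \cite{BLR}, 10.2/7, $G'$ has a compactification $X$ such that
$X(K^t)=G'(K^t)$. As $G'$ is quasi-projective, Chow's lemma allows us to take
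$X$ projective. Let $F_1,\dots,F_s$ be homogeneous polynomials over
$\cO_{K^t}$ whose zero set in the ambient projective space is
$X\setminus G'$.

We use the following consequence of \cite{MB}, Theorem 1.2. Let $\cO$ be a
henselian valuation ring such that the completion of its field of fractions
is separable over that field. If an $\cO$-scheme of finite presentation has
no $\cO$-point, then it has no point modulo some non-zero element of $\cO$.
This applies to $\cO_{K^t}$. Indeed, a finite purely inseparable extension
of $K^t$ comes from a purely inseparable extension of the same degree of some
$K(d)$. The latter is defectless because $K(d)$ is complete, and its
ramification index and residue degree persist over $K^t$ and over the
completion of $K^t$. So the extension is linearly disjoint from this
completion.

Hence there is a constant $c$ such that every point $x\in G'(K^t)$, written
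with homogeneous coordinates of minimal valuation $0$, satisfies
$v(F_i(x))<c$ for some $i$. This inequality defines a bounded subset of the
affine open $X\setminus\{F_i=0\}$ of $G'$.
\end{proof}

Choose a finite normal extension $L/K$ over which there is an exact sequence
\[
0\to U\to G_L\to S\to0,
\]
where $U$ is a successive extension of copies of $\Ga$, and $S$ is an
extension of an abelian variety with semi-stable reduction by a split torus.
Let $\cS$ be the identity component of the N\'eron model of $S$. It is a
semi-abelian scheme, and its formation commutes with finite extensions of
$L$ (\cite{BLR}, \S7.4 and \S10.1). Put
\[
B=\{x\in G(K^t)\mid\text{the image of $x$ in $S(\Kb)$ lies in }
\cS(\cO_{\Kb})\}.
\]
The N\'eron mapping property for $S$ over $LK(d)$ shows that
$N(d)\subseteq B$ for all $d\in\N'$.

\begin{proposition}\label{ambient}
There is a smooth separated group scheme $\cH$ of finite type over $\cO_L$,
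with generic fiber $G_L$, such that:
\begin{enumerate}[{\rm(1)}]
\item $B\subseteq\cH(\cO_{\Kb})$;
\item for every $d\in\N'$, the identity of $G$ extends to a morphism
$\cG(d)^0\to\cH$ after base change to $\cO_{LK(d)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $D$ be the maximal split torus of $G_{K^t}$ and let $G'=G_{K^t}/D$.
An extension of $\Ga$ or of $\Gm$ by a split torus is trivial, so $G'$
satisfies the hypothesis of Lemma \ref{bounded}. Over $\Kb$, the map
$G\to G'\times S$ has kernel $D\cap U=0$, so it is a closed immersion. Hence
$B$ is bounded in $G$.

Write $G_L=H_s\to\dots\to H_0=S$, with successive kernels $\Ga$. We
construct by induction smooth models $\cH_i$ of $H_i$ in which the image of
$B$ is integral, starting with $\cH_0=\cS$. Cover $\cH_{i-1}$ by finitely
many affine opens $V_\alpha$. The $\Ga$-torsor $H_i\to H_{i-1}$ is trivial
over the generic fiber of $V_\alpha$; let $y_\alpha$ be a fiber coordinate.
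The transition maps of the torsor, and the addition, inverse and unit of
$H_i$, are described by finitely many regular functions on generic fibers of
$\cO_L$-schemes of finite type. If we replace every $y_\alpha$ by
$\pi^ay_\alpha$ with $a$ large, these functions become integral. They then
define a smooth group scheme $\cH_i$, an extension of $\cH_{i-1}$ by $\Ga$.

Each point of $B$ lies above $V_\alpha(\cO_{\Kb})$ for some $\alpha$. The
preimage of $V_{\alpha,L}$ in $H_i$ is closed in $H_i\times V_{\alpha,L}$,
so $y_\alpha$ is bounded on the part of $B$ above $V_\alpha(\cO_{\Kb})$.
After increasing $a$, the image of $B$ is therefore integral in $\cH_i$. We
take $\cH=\cH_s$.

(2) Let $X$ be the base change of $\cG(d)^0$ to $\cO_{LK(d)}$, and let
$\Gamma\subseteq X\times\cH$ be the closure of the graph of the identity. As
$k$ is separably closed, the reductions of the points of $N(d)$ are dense in
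the special fiber of $X$. By (1) they lie in the image of $\Gamma$. This
image is constructible, so it contains the generic point $\eta$ of the
special fiber. A local ring of $\Gamma$ above $\eta$ dominates the valuation
ring $\cO_{X,\eta}$ and has the same field of fractions, so it equals
$\cO_{X,\eta}$. Thus the rational map from $X$ to $\cH$ is defined in
codimension one. By Weil's extension theorem (\cite{BLR}, 4.4/1) it is a
morphism.
\end{proof}

\begin{remark}\label{wild}
Write $L\cap K^t=K(d_1)$. Then $[L:K(d_1)]$ is a power of $p$. Replacing $K$
by $K(d_1)$ changes neither $K^t$ nor $B$, and we can keep the same $L$ and
$\cH$.
\end{remark}

\section{Lifting curves to the Weil restriction}\label{lifting}

We keep $L$ and $\cH$ as in \S\ref{model}, and we suppose in this section
that \emph{$[L:K]$ is a power of $p$}. The notation of \S\ref{curves} then
applies. Consider the exact sequence of smooth $K$-groups
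\[
0\to G\to R\xrightarrow{\ f\ }Q\to0,\qquad R=\Res_{L/K}G_L.
\]
For a smooth $K$-group $X$, let $C(X)$ be the kernel of
$X(K[[T]])\to X(K)$. Choose regular functions which are coordinates along
the unit section of $\cH$, and let $\widehat\cH$ be the resulting formal
group law. Then $C(R)=C(\widehat\cH)$, so the elements of $C(R)$ have a
radius. The subgroup $C(G)$ is the kernel of $f:C(R)\to C(Q)$. The map $f$
commutes with $V$ and with $[a]$ for $a\in K$, hence with the
$\varepsilon_\ell$ and the $\theta_r$.

\begin{lemma}\label{target}
There is a smooth model $\cQ$ of $Q_L$ over $\cO_L$ with the following
properties, where $C(Q)$ is viewed as a subgroup of $C(\widehat\cQ)$.
\begin{enumerate}[{\rm(1)}]
\item For all $\gamma\in C(R)$ we have $w(f\gamma)\ge w(\gamma)$.
\item Let $r\in d^{-1}\Z$ with $d\in\N'$, and suppose $w(\gamma)>r$. Then
$f$ maps the point $\gamma(\pi^{-r})$ of $G(L(d))=R(K(d))$ to the point
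$(f\gamma)(\pi^{-r})$ of $Q(L(d))$.
\item There is a constant $\kappa\ge0$ such that, for any $r\in\R$, any
$s=\sum s_mT^m\in C(Q)$ with $v(s_m)\ge mr+\kappa$ for all $m$ lies in
$f(C(R)^r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(b_i)$ be the basis of $L/K$ formed by the products $\pi_L^au$, where
$\pi_L$ is a uniformizer of $L$, $0\le a<e$, and $u$ runs through liftings
of a basis of the residue extension. As $e$ is a power of $p$,
\begin{equation}\label{orth}
v\Big(\sum_ix_ib_i\Big)=\min_iv(x_ib_i)\quad\text{for all }x_i\in K^t.
\end{equation}
View $L\otimes_KL$ as an $L$-algebra through the first factor, and let $\cA$
be the $\cO_L$-submodule with basis $(b_i^{-1}\otimes b_i)_i$. For
$z=\sum x_ib_i$ with $x_i\in K$, we have
$1\otimes z=\sum x_ib_i\,(b_i^{-1}\otimes b_i)$. So $\cA$ is spanned by the
tensors $a\otimes z$ with $v(a)+v(z)\ge0$. In particular it is a ring
containing $1\otimes\cO_L$. Pull $\cH$ back to $\cA$ by
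$z\mapsto1\otimes z$, and let $\cR$ be the Weil restriction of the result
from $\cA$ to $\cO_L$. This is a smooth model of $R_L$ (\cite{BLR}, 6.4/1,
7.6/4 and 7.6/5). Let $\cQ$ be the quotient of $\cR$ by the schematic
closure of $G_L$. It is a scheme by \cite{An}, Th\'eor\`eme 4.C, and it is
smooth because $\cR$ is. We choose regular coordinates along its unit
section.

The components, in the basis of $\cA$, of the coordinates of $\cH$ are
coordinates on $\cR$. Consider an element of $C(R)$, or a point of
$\widehat\cH(\m_{L(d)})\subseteq R(K(d))$, and write its $\cH$-coordinates
as $\sum x_ib_i$, with the $x_i$ defined over $K[[T]]$ or $K(d)$
respectively. After extension of scalars to $L$, its $\cR$-coordinates are
the $x_ib_i$. By \eqref{orth}, passing from $\cH$ to $\cR$ changes neither
the radius of a curve nor the valuation of a point, and it commutes with
evaluation. As $\cR\to\cQ$ is given by power series over $\cO_L$, we get (1)
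and (2).

The morphism $f$ is smooth, so it has a $K$-analytic section $\sigma$ near
the origin, with $\sigma(0)=0$. In the coordinates of $\cQ$ and $\cR$, it is
given by convergent power series over $L$. Choose an integer $\kappa\ge0$
such that $\sigma(\pi^\kappa X)$ has coefficients in $\cO_L$. For $s$ as in
(3), the curve $\sigma\circ s\in C(R)$ lifts $s$ and has radius at least
$r$.
\end{proof}

\begin{definition}
The \emph{lifting radius} of $s\in C(Q)$ is
\[
\nu(s)=\sup\{w(\gamma)\mid\gamma\in C(R),\ f\gamma=s\}.
\]
We have $\nu(s)\le w(s)$. We denote by $\cE$ the set of real numbers of the
form $\nu(s)$, where $s\in C(Q)$ satisfies $w(s)\ge\nu(s)+\delta_0$.
\end{definition}

\begin{theorem}\label{finite}
The set $\cE$ is a finite union of classes modulo $\Z$.
\end{theorem}

\begin{proof}
The operator $[\pi]$ adds $1$ to both $w$ and $\nu$, so $\cE+\Z=\cE$. Let
$x\in\R$, and put $a=x+\delta_0$ and $b=x+\delta_0/2$. Every element of
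$\cE\cap[x,b)$ has the form $\nu(s)$ with $s$ in
$M=\{s\in C(Q)\mid w(s)\ge a\}$. So it is enough to show that $\nu$ takes
only finitely many real values smaller than $b$ on $M$.

For $r\le b$, put $M(r)=M\cap f(C(R)^r)$. These $\Lambda$-submodules
decrease as $r$ increases, and they contain $M(b)$. An element $s\in M$ lies
in $M(r)$ if $r<\nu(s)$, and does not lie in it if $r>\nu(s)$. Hence the
number of values in question is at most the length of the $\Lambda$-module
$M/M(b)$. Let us show that this length is finite.

Let $M_m$ be the submodule of the curves in $M$ which vanish modulo $T^m$.
If $m(a-b)\ge\kappa$, then $M_m\subseteq M(b)$ by Lemma \ref{target}(3). For
each $m$, the coefficient of $T^m$ embeds $M_m/M_{m+1}$ in a bounded
$\cO_K$-lattice of $\Lie Q$, on which $[u]$ acts as $u^m$. On the other
hand, if $c\in L^g=\Lie R$ and $v(c)\ge ma$, then $f$ maps the curve $cT^m$
into $M_m\cap M(b)$. As $\Lie R\to\Lie Q$ is surjective, the leading
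coefficients of these images form an $\cO_K$-lattice of $\Lie Q$. By
Lemma \ref{length}, the module $M_m/(M_{m+1}+M_m\cap M(b))$ has finite
length. These modules are the graded pieces of a finite filtration of
$M/M(b)$.
\end{proof}

\section{Rationality of the jumps}\label{jumps}

We now express $\Lie\cG(d)$ in terms of radii of curves and prove the main
theorem. Until Theorem \ref{main}, we still suppose that $[L:K]$ is a power
of $p$.

\begin{proposition}\label{comparison}
Let $d\in\N'$ and $r\in d^{-1}\Z$.
\begin{enumerate}[{\rm(1)}]
\item If $\gamma\in C(G)$ and $w(\gamma)\ge r$, then $\gamma(\pi^{-r}T)$
lies in $\cG(d)^0(\cO(d)[[T]])$.
\item Let $\xi\in\g$. Then $\pi^{-r}\xi\in\Lie\cG(d)$ if and only if $\xi$
is the tangent vector of a curve $\gamma\in C(G)$ with $w(\gamma)\ge r$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $A=\cO(d)[[T]]$. The curve $\gamma(\pi^{-r}T)$ has integral
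coordinates, so it is a point of $\cH(\cO_{L(d)}[[T]])$. It therefore gives
a point of $G(A[1/\pi]\otimes_KL)=R(A[1/\pi])$. Its image in $Q$ is zero,
because this is so over the larger ring $K(d)[[T]]$. So it lies in
$G(A[1/\pi])$, which is $\cG(d)(A)$ by Lemma \ref{popescu}. As it vanishes
at $T=0$, it factors through the identity component.

(2) The condition is sufficient by (1). Conversely, suppose
$\pi^{-r}\xi\in\Lie\cG(d)$. By smoothness, there is a point
$\gamma_1\in\cG(d)^0(A)$ which vanishes at $T=0$ and has tangent vector
$\pi^{-r}\xi$. By Proposition \ref{ambient}(2), its $\cH$-coordinates are
integral. So $\gamma_2=\gamma_1(\pi^rT)$ is a curve on $G$ over $K(d)$, with
tangent vector $\xi$ and radius at least $r$. The group
$\Gal(K(d)/K)=\Gal(L(d)/L)$ preserves these properties. The average
$d^{-1}\sum_\sigma\sigma(\gamma_2)$ over this group is the required curve.
\end{proof}

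\begin{definition}
For $\xi\in\g$, let $\lambda(\xi)$ be the supremum of the radii of the
curves in $C(G)$ with tangent vector $\xi$.
\end{definition}

We have $\lambda(a\xi)=v(a)+\lambda(\xi)$ for $a\in K$, and
$\lambda(\xi+\xi')\ge\min\{\lambda(\xi),\lambda(\xi')\}$. If $\xi\ne0$, then
$\lambda(\xi)$ is a real number: it is at most the valuation of $\xi$ in the
coordinates of $\cH$, and it is not $-\infty$ by
Proposition \ref{comparison}(2).

\begin{lemma}\label{attained}
Let $\xi\in\g$ be non-zero. There is a $p$-typical curve $\gamma\in C(G)$
with tangent vector $\xi$ and radius $\lambda(\xi)$.
\end{lemma}

\begin{proof}
For $r<\lambda(\xi)$, the curves in $C(G)$ with tangent vector $\xi$ and
radius at least $r$ form a coset of a $\Lambda$-submodule of $C(R)$. It is
closed, since $f$ is continuous for coefficientwise convergence. Let $r$
increase to $\lambda(\xi)$. By Lemma \ref{compact} these cosets have a
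common element, and we take its $p$-typical part.
\end{proof}

\begin{proposition}\label{rational}
For every non-zero $\xi\in\g$, the number $\lambda(\xi)$ is rational.
\end{proposition}

\begin{proof}
Put $r=\lambda(\xi)$. We may suppose $r\notin\Z[1/p]$. Let $\gamma$ be as in
Lemma \ref{attained}, and expand it in $C(R)=C(\widehat\cH)$ by
Lemma \ref{expansion}. For $n\ge1$ we can write
\[
\gamma=\gamma_n+V^n\tau_n,\qquad
\gamma_n=\sum_{i<n}V^iE(u_i),\qquad
\tau_n=\sum_{i\ge n}V^{i-n}E(u_i),
\]
with $v(u_i)\ge p^ir$. In particular $w(\tau_n)\ge p^nr$. If $i<n$ and
$u_i\ne0$, the number $p^{n-i}v(u_i)$ lies in $e^{-1}\Z$ and is at least
$p^nr$. It is not equal to $p^nr$, because $e^{-1}\Z\subset\Z[1/p]$. Hence
\begin{equation}\label{head}
p^nw(\gamma_n)\ge p^nr+\delta(p^nr).
\end{equation}

Put $s_n=f\tau_n$. As $f\gamma=0$, we have $V^ns_n=-f\gamma_n$. By
\eqref{head} and Lemma \ref{target}(1),
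\[
w(s_n)\ge p^nr+\delta(p^nr).
\]
We claim that $\nu(s_n)=p^nr$. The lifting $\tau_n$ gives
$\nu(s_n)\ge p^nr$. If $s_n$ had a lifting $\tau$ with $w(\tau)>p^nr$, then
$\gamma_n+V^n\tau$ would be a curve in $C(G)$ with tangent vector $\xi$, and
by \eqref{head} its radius would exceed $r$. This contradicts the definition
of $r$, and proves the claim.

Thus $p^nr\in\cE$ whenever $\delta(p^nr)\ge\delta_0$. By Lemma \ref{gap}
this happens for infinitely many $n$. By Theorem \ref{finite} there are
$n\ne n'$ such that $(p^n-p^{n'})r\in\Z$.
\end{proof}

We now drop the assumption on $[L:K]$.

\begin{theorem}\label{main}
Let $K$ be a complete discretely valued field whose residue field $k$ is
separably closed of characteristic $p>0$, with $[k:k^p]$ finite. Let $G$ be
a wound group of dimension $g$ over $K$. Then there are a basis
$\xi_1,\dots,\xi_g$ of $\g$ and rational numbers
$0\le j_1\le\dots\le j_g<1$ such that, for every $d\in\N'$,
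\[
\Lie\cG(d)=\bigoplus_{1\le i\le g}\cO(d)\,\pi^{-\lfloor dj_i\rfloor/d}\xi_i.
\]
In particular $j_i(d)=\lfloor dj_i\rfloor$, and the jumps of $G$ are the
rational numbers $j_i$.
\end{theorem}

\begin{proof}
Apply the preceding results over the field $K(d_1)$ of Remark \ref{wild}.
Rescale the resulting function $\lambda$ to our normalization of $v$, and
restrict it to $\g$. It takes rational values on non-zero vectors. By
Proposition \ref{comparison}(2), Lemma \ref{attained} and Lemma \ref{fixed},
for all $\xi\in\g$, $d\in\N'$ and $r\in d^{-1}\Z$,
\begin{equation}\label{criterion}
\pi^{-r}\xi\in\Lie\cG(d)\iff\lambda(\xi)\ge r.
\end{equation}
The function $\lambda$ is an additive ultrametric norm on a finite
dimensional space over a complete discretely valued field, so it has an
orthogonal basis. After scaling and reordering, we get a basis $(\xi_i)$ and
rational numbers $0\le j_1\le\dots\le j_g<1$ such that
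\[
\lambda\Big(\sum_ia_i\xi_i\Big)=\min_i\,(v(a_i)+j_i)
\quad\text{for all }a_i\in K.
\]
The lattice $\Lie\cG(d)$ is stable under $\Gal(K(d)/K)$, so it is spanned by
the eigenvectors of this group that it contains. These have the form
$\pi^{-r}\sum a_i\xi_i$ with $r\in d^{-1}\Z$ and $a_i\in K$. By
\eqref{criterion}, such a vector lies in $\Lie\cG(d)$ if and only if
$v(\pi^{-r}a_i)\ge-\lfloor dj_i\rfloor/d$ for all $i$.
\end{proof}

\begin{remark}
The integers $j_i(d)$ are the breaks of Edixhoven's filtration of level $d$
(\cite{OV}, \S2.1). So for $\alpha\in\Z_{(p)}\cap[0,1]$, the step of index
$\alpha$ of the filtration has dimension $|\{i\mid j_i\ge\alpha\}|$. This
function of $\alpha$ is left continuous, and $1$ is never a jump. Both
points were left open in \emph{loc.\ cit.}
\end{remark}

\section{Component groups and the zeta function}\label{last}

In \S\ref{jumps}, Theorem \ref{finite} was used to exclude infinite orbits
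of multiplication by $p$ on $\R/\Z$. We now apply it to the periodic orbits,
which are those that can contribute components. Put
$N=\bigcup_{d\in\N'}N(d)\subseteq B$. Let $Y\subseteq B$ be the subgroup of
the points which reduce to zero in $\cH$.

\begin{proposition}\label{formal-part}
Suppose that $[L:K]$ is a power of $p$. Let $d_0\in\N'$ be a common
denominator of the elements of $\cE\cap\Z_{(p)}$. Then
$Y\subseteq G(K(d_0))+N$.
\end{proposition}

\begin{proof}
Let $x\in Y\cap G(K(d))$, so that $x\in\widehat\cH(\m_{L(d)})$. By
Lemma \ref{gap}, we can choose the set $\Omega$ of Proposition \ref{points}
so that $\delta(r)\ge\delta_0$ for all $r\in\Omega$. By that proposition,
\[
x=\sum_{r\in\Omega}x_r,\qquad x_r=\gamma_r(\pi^{-r}),\qquad
\gamma_r\in P_r(\widehat\cH).
\]
By Lemma \ref{target}, $f\gamma_r$ lies in $P_r(\widehat\cQ)$, and
$\sum_r(f\gamma_r)(\pi^{-r})=f(x)=0$. Applying Proposition \ref{points} to
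$\widehat\cQ$, we get curves $s_r$ such that
\[
f\gamma_r=(1-\theta_r)s_r,\qquad w(s_r)\ge r+\delta_0.
\]
Evaluating at $\pi^{-r}$ gives $f(x_r)=0$. So $x_r\in G(K(\pi^r))$.

The sum $\tau_r=\sum_{i\ge0}\theta_r^i\gamma_r$ converges $T$-adically in
$C(R)$, and $w(\tau_r)\ge r$. As $1-\theta_r$ is injective on curves,
$f\tau_r=s_r$. Hence $s_r\in C(Q)$ and $\nu(s_r)\ge r$.

If $\nu(s_r)=r$, then $r\in\cE$, and so $x_r\in G(K(d_0))$. Otherwise $s_r$
has a lifting $\tau$ with $w(\tau)>r$. Then
$\gamma=\gamma_r-(1-\theta_r)\tau$ lies in $C(G)$, has radius greater than
$r$, and takes the value $x_r$ at $\pi^{-r}$. Choose $r'\in\Z_{(p)}$ with
$r<r'\le w(\gamma)$. The point $x_r$ is the value of $\gamma(\pi^{-r'}T)$ at
$T=\pi^{r'-r}$, so it lies in $N$ by Proposition \ref{comparison}(1).
\end{proof}

\begin{proposition}\label{p-part}
There is $d_2\in\N'$ with the following property. If $d\in\N'$, and $d'$ is
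a divisor of $d$ which is divisible by $\gcd(d,d_2)$, then
$\Phi(d')\otimes\Z_{(p)}\to\Phi(d)\otimes\Z_{(p)}$ is an isomorphism.
\end{proposition}

\begin{proof}
Put $\Psi=(G(K^t)/N)\otimes\Z_{(p)}$ and $\Gamma_d=\Gal(K^t/K(d))$. The
finite quotients of $\Gamma_d$ have order prime to $p$, so taking
$\Gamma_d$-invariants is exact on discrete $\Z_{(p)}$-modules. For
$m\in\N'$, the trace extends to a morphism
$\Res_{\cO(dm)/\cO(d)}\cG(dm)^0\to\cG(d)$, whose source has connected
fibers. So if $x\in N(dm)\cap G(K(d))$, then $mx\in N(d)$. It follows that
\[
\Psi^{\Gamma_d}=\Phi(d)\otimes\Z_{(p)}.
\]
As $\Gamma_d$ and $\Gamma_{d_2}$ generate $\Gamma_{\gcd(d,d_2)}$, it is
enough to find an open subgroup $\Gamma_{d_2}$ which acts trivially on
$\Psi$. For this we may suppose that $[L:K]$ is a power of $p$
(Remark \ref{wild}). Then $\Gamma_1=\Gal(LK^t/L)$.

Filter $\Psi$ by the images of $Y\otimes\Z_{(p)}$ and $B\otimes\Z_{(p)}$. By
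exactness of invariants, it is enough to show that $\Gamma_{d_0}$ acts
trivially on the three graded pieces. For the first, this is
Proposition \ref{formal-part}. The group $B/Y$ embeds in the group of points
of $\cH$ over the residue field of $L$, on which $\Gamma_1$ acts trivially.
Finally, $G(K^t)/B$ embeds in the direct limit of the component groups of
$S$ over the fields $L(d)$. Each of these is an extension of the component
group of the abelian part of $S$ by a quotient of that of the split torus
(\cite{BLR}, proof of 10.1/7). The action on the latter is trivial. So is
the action on the former, which is a quotient of the component group of a
split torus by uniformization (\cite{FC}, III.8.2). Hence the action becomes
trivial after tensoring with $\Z_{(p)}$.
\end{proof}

\begin{theorem}\label{components}
Let $G$ be a wound group over $K$. There are $d_G\in\N'$, and integers
$t(d')\ge0$ indexed by the divisors $d'$ of $d_G$, such that for every
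$d\in\N'$,
\[
|\Phi(d)_\tors|=(d/d')^{t(d')}\,|\Phi(d')_\tors|,
\qquad\text{where }d'=\gcd(d,d_G).
\]
\end{theorem}

\begin{proof}
Take $d_G=d_1d_2$, with $d_1$ as in Remark \ref{wild}. By
Proposition \ref{p-part}, the $p$-parts of the two sides agree.

Let $\ell\ne p$ be a prime. Let $M$ be the submodule of the Tate module
$T_\ell G$ fixed by wild inertia, and let $\sigma$ be a topological
generator of $\Gal(K^t/K)$. The group $N(d)$ is $\ell$-divisible and
$\Phi(d)$ is finitely generated. So $\Phi(d)[\ell^\infty]$ is the quotient
of $G(K(d))[\ell^\infty]=(M\otimes\Q_\ell/\Z_\ell)^{\sigma^d}$ by its
maximal divisible subgroup. By the snake lemma,
\[
\Phi(d)[\ell^\infty]\simeq\big(M/(\sigma^d-1)M\big)_\tors.
\]
The absolute Galois group of $L$ acts unipotently on $T_\ell G=T_\ell S$, so
$\sigma^{d_G}$ is unipotent on $M$. Put $\tau=\sigma^{d'}$ and $m=d/d'$, and
let $u=1+\tau+\dots+\tau^{m-1}$. Then $(\sigma^d-1)M=u(\tau-1)M$. The
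eigenvalues of $\tau$ are roots of unity of order dividing $d_G/d'$, which
is prime to $m$. For such an eigenvalue $\zeta\ne1$, the number
$(\zeta^m-1)/(\zeta-1)$ is a unit. Hence the determinant of $u$ on
$(\tau-1)M$ is a unit times $m^t$, where $t$ is the multiplicity of the
eigenvalue $1$ of $\tau$ on $(\tau-1)M$. It follows that
$|\Phi(d)[\ell^\infty]|/|\Phi(d')[\ell^\infty]|$ is the $\ell$-part of
$m^t$, and that
\begin{equation}\label{rank}
\operatorname{rank}M^{\sigma^d}=\operatorname{rank}M^{\sigma^{d'}}.
\end{equation}

It remains to see that $t$ is independent of $\ell$. We have $t=a-b$, where
$a$ is the multiplicity of the eigenvalue $1$ of $\tau$ on $M$, and $b$ is
the rank of $M^\tau$. The integer $b$ is the rank of the Tate module of
$\cG(d')_k^0$, so it is independent of $\ell$. The integer $a$ is the
multiplicity of the trivial representation of the absolute Galois group of
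$K(d')$ in the semi-simplification of $T_\ell G\otimes\Q_\ell$. This space is
an extension of the rational Tate module of an abelian variety over $K$ by
that of a torus over $K$ (\cite{BLR}, \S9.2). On both, the traces of the
elements of inertia are integers independent of $\ell$ (\cite{SGA}, IX,
Th\'eor\`eme 4.3, for the abelian variety). So $a$ is independent of $\ell$
as well.
\end{proof}

\begin{lemma}\label{class}
Suppose that $k$ is algebraically closed. Let $d\in\N'$ and
$d'=\gcd(d,d_G)$. Then $[\cG(d)_k^0]=[\cG(d')_k^0]$ in
$K_0(\mathrm{Var}_k)$.
\end{lemma}

\begin{proof}
Let $S_d$ be the quotient of $\cG(d)_k^0$ by its unipotent radical. Torsors
under $\Ga$ are Zariski locally trivial, so
$[\cG(d)_k^0]=\LL^{g-\dim S_d}[S_d]$. It is thus enough to show that
$S_{d'}\simeq S_d$.

Let $X$ be the special fiber of $\Res_{\cO(d)/\cO(d')}\cG(d)^0$, and let $W$
be its unipotent radical. Then $X/W=S_d$. Let $\mu=\Gal(K(d)/K(d'))$. By
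Lemma \ref{fixed}, $\cG(d')_k^0=(X^\mu)^0$. The group $W$ is killed by a
power of $p$, so $W^\mu$ is a direct factor of $W$, and is therefore smooth
and connected. Hence $S_{d'}=(X^\mu)^0/W^\mu$ is a closed subgroup of $S_d$.
By \eqref{rank}, the $\ell$-adic Tate modules of these two semi-abelian
varieties have the same rank. So they are equal.
\end{proof}

\begin{theorem}\label{zeta}
Suppose that $k$ is algebraically closed, and let $G$ be a wound group over
$K$. Let $c$ be the sum of the jumps of $G$, and let $t$ be the largest of
the integers $t(d')$ of Theorem \ref{components}. Let $n$ be a positive
multiple of $p\,d_G$ such that all the $nj_i$ are integers. Then
\[
(1-\LL^{nc}x^n)^{t+1}Z_G(x)\in K_0(\mathrm{Var}_k)[x].
\]
\end{theorem}

\begin{proof}
Fix $a\in\N'$ with $a<n$, and put $a'=\gcd(a,d_G)$. If $d=a+in$ with
$i\ge0$, then $d\in\N'$ and $\gcd(d,d_G)=a'$. By Theorem \ref{main},
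Theorem \ref{components} and Lemma \ref{class}, the terms of $Z_G(x)$ of
degree congruent to $a$ modulo $n$ add up to
\[
[\cG(a')_k^{\mathrm{qc}}]\,\LL^{j_1(a)+\dots+j_g(a)}x^a
\sum_{i\ge0}\Big(\frac{a+in}{a'}\Big)^{t(a')}(\LL^{nc}x^n)^i.
\]
The coefficient in the last sum is a polynomial in $i$ of degree at most
$t$, with integer coefficients. So the sum becomes a polynomial in $x$ after
multiplication by $(1-\LL^{nc}x^n)^{t+1}$.
\end{proof}

\end{document}
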